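\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{Temperature chaos in the Viana--Bray model\\ and other diluted spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Viana--Bray model, the Ising spin glass on a sparse Erd\H{o}s--R\'enyi graph, is chaotic in temperature. For every average degree, every symmetric coupling distribution of finite positive variance, and every two distinct positive temperatures, configurations drawn from the two Gibbs measures of one instance have overlap tending to zero. This holds even when two configurations drawn at the same temperature have absolute overlap close to one. Our theorem covers a class of sparse models with spin-flip symmetry, which also includes random NAE-$K$-SAT at positive temperature. To our knowledge it is the first proof of temperature chaos on sparse random graphs, where the effect was predicted by Parisi and Rizzo.

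The proof uses an overlap interpolation like the one that Gamarnik and Sudan used against local algorithms. We resample the disorder one sign at a time and follow the overlap, which has to fall to zero. The steps are of two kinds. We show that the colder system can lose overlap only at steps of the first kind, and the hotter system only at steps of the second. An overlap shared by the two systems could therefore never be lost, so there is none.
\end{abstract}

\section{Introduction}

In this paper we ask how the equilibrium state of a spin glass depends on its temperature. A ferromagnet keeps the same order as it is cooled. A spin glass is expected to lose its order under every change of temperature, however small, and to acquire an unrelated one. This prediction is called \emph{temperature chaos}. It goes back to McKay, Berker and Kirkpatrick~\cite{MBK82}, Fisher and Huse~\cite{FH86}, and Bray and Moore~\cite{BM87}. Replica calculations support it for the Sherrington--Kirkpatrick (SK) model~\cite{RC03} and for spin glasses on sparse random graphs~\cite{PR10}.

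Rigorous results have concerned fully connected models. Following work of Chen and Panchenko~\cite{CP13} and Chen~\cite{Che14}, Panchenko~\cite{Pan16} proved temperature chaos for generic mixed even $p$-spin models, whose Hamiltonians contain interactions of infinitely many orders. It is also known for certain mixed spherical models~\cite{CP17,BSZ20}. It is not automatic, since it fails in pure spherical models at low temperature~\cite{Sub17}. We are aware of no earlier proof for a model on a sparse random graph.

\subsection{Our setting and results}

The standard sparse spin glass is the model of Viana and Bray~\cite{VB85}. It has $n$ spins $\sigma_i\in\{-1,1\}$ and about $dn$ random edges. The edges carry independent couplings with a symmetric distribution, such as $\pm1$ or Gaussian. Fix one instance and draw $\sigma^1$ and $\sigma^2$ independently from its Gibbs measures at inverse temperatures $\beta_1$ and $\beta_2$. Their \emph{overlap} is $R=n^{-1}\sum_i\sigma^1_i\sigma^2_i$. In this model, temperature chaos is the statement that $R\to0$ in probability whenever $\beta_1\ne\beta_2$.

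Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:VB}) proves this statement. For every $d>0$ and all distinct $\beta_1,\beta_2\in(0,\infty)$ there is a $c>0$ such that
\[
\E R^2\le(\ln n)^{-c}\qquad\text{for all large }n .
\]
The couplings need only a finite positive variance. We add no perturbation to the Hamiltonian, and we exclude no values of the parameters. The theorem applies to other sparse models with random signs and spin-flip symmetry as well, in particular to NAE-$K$-SAT for every $K\ge2$ and at every clause density (Corollary~\ref{cor:NAE}).

The behavior at equal temperatures is very different. For $\pm1$ couplings and $\beta_1=\beta_2=\beta$ one has
\[
\E R^2\ge1-\frac{\sqrt{2\ln2/d}}{\tanh\beta}
\]
(Proposition~\ref{prop:same}). So for large $d$ each Gibbs measure lies mostly near one configuration and its negative, while the configurations belonging to any two temperatures are nearly orthogonal.

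For sparse models, the previous chaos theorems concern a change in the \emph{disorder}. Chen and Panchenko~\cite{CP18} proved disorder chaos at zero temperature and large degree. Chen, Kim and Sen~\cite{CKS24} proved it for diluted mixed $p$-spin models, by extending a spectral argument of Chatterjee~\cite{Cha23}. In those results the two systems differ by fresh randomness, which can be averaged out. A change of temperature brings no fresh randomness, and this is the difficulty we have to overcome.

\subsection{Techniques}

Our argument resembles the method by which Gamarnik and Sudan~\cite{GS14} showed that sequential local algorithms fail on random NAE-$K$-SAT. They replace the random seeds of the algorithm by independent copies, one seed at a time, and follow the overlaps of the outputs. The overlaps have to travel from one extreme to the other. A separate theorem about the random instance shows that the passage is impossible.

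Our interpolation is similar, with the Gibbs measure in place of the algorithm and the signs of the couplings in place of the seeds. The obstruction has to be different. In~\cite{GS14} a range of overlap values is forbidden, and no such gap is available for all degrees and temperatures. We instead restrict the \emph{steps} at which the overlap can move.

A sparse random graph contains linearly many \emph{chains}, that is, paths whose interior vertices have degree two. With $\pm1$ couplings, a chain of length $j$ acts on its endpoints like one weak edge of strength about $(\tanh\beta)^j$. Consider the chains of lengths $k$ and $2k$. Relative to the short chains, the long ones are much stronger in the colder system than in the hotter one. We resample one sign on each of these chains in a random order, with the two lengths proceeding at different rates. For a suitable ratio of the rates, Theorem~\ref{thm:overlap} shows that the colder system loses almost all of its self-overlap on long chains, and the hotter system on short chains. At each step, the loss of overlap between the two systems is at most the geometric mean of their individual losses. The total loss is therefore small, and so was the overlap at the start.

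We do not know how many steps it takes for the overlap to decay, and the proof of Theorem~\ref{thm:overlap} must avoid this question. The endpoints of a chain form a uniformly random pair. Hence the two-spin correlation, which determines the overlap, is essentially the derivative of the free energy in the sign of a chain of \emph{either} length. Mixed derivatives commute, so the effect of long chains on the derivative at a short chain can be traded for the effect of short chains on the derivative at a long one. Lemma~\ref{lem:exchange} performs this exchange on all time scales at once.

Three ideas are borrowed from other work. The Fourier description of resampling is standard in the study of noise sensitivity~\cite{BKS99}. The use of sign symmetry to locate the Fourier spectrum comes from~\cite{Cha23,CKS24}, and the relation between disorder chaos and small free energy fluctuations from~\cite{Cha09}. Finally, Chen and Panchenko~\cite{CP13} exploited terms of the Hamiltonian whose strengths in the two systems are not proportional. In their setting such terms are part of the hypothesis. Here the graph supplies them.

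\subsection{Contrast with the physics literature}

Our result differs from the replica predictions in two ways. First, those calculations estimate the free energy cost of forcing a nonzero overlap, and they suggest that such an overlap is exponentially unlikely. We prove that its probability vanishes, but at a much slower rate. Second, the calculation of Parisi and Rizzo~\cite{PR10} is an expansion in the order parameter within the replica formalism. Our proof assumes nothing about the structure of the Gibbs measure, and it applies in every phase.

The mechanism is nevertheless close to the one proposed in physics. Krzakala and Martin~\cite{KM02} explained chaos by random entropies of the competing states, and chains are one source of such entropies. Parisi and Rizzo found that chaos on sparse graphs is much stronger than in the SK model, except on regular graphs with $\pm1$ couplings. Our argument also depends on the irregularity of the graph, and it says nothing about that exceptional case.

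\subsection{Future work}

We do not treat the SK model, the Edwards--Anderson model on $\mathbb Z^D$, or random regular graphs. We also leave open zero temperature, pure $K$-spin interactions with $K\ge3$, and models without the symmetries of Observation~\ref{obs:sym}, such as $K$-SAT. Lemma~\ref{lem:exchange} holds for every function of independent signs, so it may be of use in some of these cases. It would also be interesting to find how fast $|\beta_1-\beta_2|$ can shrink with $n$ while chaos persists.

\paragraph{Organization and notational conventions.}
Section~\ref{sec:statement} states the main result and its applications. Section~\ref{sec:influence} estimates the influence of the signs on the free energy. Section~\ref{sec:overlap} defines the interpolation and proves the restriction on overlaps along it. Section~\ref{sec:proof} completes the proof.

We write $[n]=\{1,\dots,n\}$. The notations $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and may depend on the model and the temperatures. They are uniform in all other parameters, including the chain lengths and the resampling rates.

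\section{Formal statement of main result}\label{sec:statement}

\subsection{Symmetric diluted models}

Fix an integer $K\ge2$, a density $d>0$, and a random function $\chi:\{-1,1\}^K\to\mathbb R$ satisfying
\begin{equation}\label{eq:assume}
\chi(-y)=\chi(y)\ \text{ for all }y,\qquad \E\|\chi\|_\infty^2<\infty .
\end{equation}
We call these data a \emph{symmetric diluted model}.

\paragraph{Random instances.}
The instance $\Phi(n,dn)$ has variables $1,\dots,n$ and a Poisson number of clauses with mean $dn$. A clause $C$ consists of uniform variables $i_{C,1},\dots,i_{C,K}\in[n]$, uniform signs $\eps_{C,1},\dots,\eps_{C,K}\in\{-1,1\}$, and a copy $\chi_C$ of $\chi$. All of these choices are independent. For $\sigma\in\{-1,1\}^n$ and $\beta>0$, let
\[
H(\sigma)=\sum_C\chi_C\big(\eps_{C,1}\sigma_{i_{C,1}},\dots,\eps_{C,K}\sigma_{i_{C,K}}\big),\qquad
Z_\beta=\sum_\sigma e^{\beta H(\sigma)},\qquad F_\beta=\ln Z_\beta .
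\]
The Gibbs measure is $\mu_\beta(\sigma)=e^{\beta H(\sigma)}/Z_\beta$, and $\langle\cdot\rangle_\beta$ denotes its average.

The clauses form a Poisson process. We use the Mecke formula~\cite[Theorem~4.4]{LP17}: if $\Pi$ is a Poisson process with finite intensity $\lambda$ and $h$ is nonnegative or integrable, then
\begin{equation}\label{eq:mecke}
\E\sum_{\substack{C_1,\dots,C_j\in\Pi\\ \text{distinct}}}h(C_1,\dots,C_j;\Pi)
=\int\E\,h\big(z_1,\dots,z_j;\Pi+\delta_{z_1}+\dots+\delta_{z_j}\big)\,\lambda(dz_1)\cdots\lambda(dz_j).
\end{equation}

\paragraph{The factor graph.}
The \emph{factor graph} is the bipartite multigraph on variables and clauses in which the edge $(C,s)$ joins $C$ to $i_{C,s}$. We denote its edge set by $E$. Each edge $e=(C,s)$ carries the sign $\eps_e=\eps_{C,s}$.

\begin{observation}\label{obs:sym}
Reversing the signs of all edges at one node of the factor graph does not change $F_\beta$.
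\end{observation}

At a clause this follows from~\eqref{eq:assume}. At a variable $i$ it follows from the substitution $\sigma_i\mapsto-\sigma_i$.

\subsection{Overlaps and the main result}

Given the instance, let $\sigma^1\sim\mu_{\beta_1}$ and $\sigma^2\sim\mu_{\beta_2}$ be independent. Define
\[
R(\sigma^1,\sigma^2)=\frac1n\sum_{i=1}^n\sigma_i^1\sigma_i^2,\qquad
q_n(\beta_1,\beta_2)=\E\,R(\sigma^1,\sigma^2)^2 .
\]
Let $X_\beta=\langle\sigma_1\sigma_2\rangle_\beta$ be the correlation between variables $1$ and $2$. Since the variables are exchangeable,
\begin{equation}\label{eq:qX}
q_n(\beta_1,\beta_2)=\frac1n+\Big(1-\frac1n\Big)\E[X_{\beta_1}X_{\beta_2}].
\end{equation}

The correlation that an isolated clause induces between its first two arguments is
\[
\theta_\beta(\chi)=\frac{\sum_y y_1y_2\,e^{\beta\chi(y)}}{\sum_y e^{\beta\chi(y)}}\in(-1,1).
\]
Set $\tau(\beta)=\E\,\theta_\beta(\chi)^2$ and $\kappa(\beta)=\E\,\theta_\beta(\chi)^6$. If $\tau(\beta)>0$, then $0<\kappa(\beta)<\tau(\beta)$.

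\begin{theorem}\label{thm:main}
Consider any symmetric diluted model. Let $\beta_1,\beta_2\in(0,\infty)$ be such that $\tau(\beta_1)$ and $\tau(\beta_2)$ are positive and distinct. Then there is a $c>0$ such that, for all sufficiently large $n$,
\[
q_n(\beta_1,\beta_2)\le(\ln n)^{-c}.
\]
\end{theorem}

\subsection{The Viana--Bray model and NAE-$K$-SAT as symmetric models}

\paragraph{The Viana--Bray model.}
Take $K=2$ and $\chi(y)=Jy_1y_2$, where $0<\E J^2<\infty$. The coupling of a clause is $J_C\eps_{C,1}\eps_{C,2}$, so every symmetric distribution of finite positive variance arises. Here $\tau(\beta)=\E\tanh^2(\beta J)$, which is positive and strictly increasing on $(0,\infty)$.

\begin{coro}\label{cor:VB}
In the Viana--Bray model, $q_n(\beta_1,\beta_2)\to0$ for every $d>0$ and all distinct $\beta_1,\beta_2\in(0,\infty)$.
\end{coro}

With probability bounded away from zero, the instance has no loops and no repeated pairs. Conditioned on this event, its graph is the Erd\H{o}s--R\'enyi graph with edge probability $2d/(n+2d)$. Since $R^2\ge0$, the corollary holds on that graph too.

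The next estimate shows that the conclusion fails badly at equal temperatures.

\begin{proposition}\label{prop:same}
In the Viana--Bray model, for every $n$ and $\beta>0$,
\[
q_n(\beta,\beta)\ge1-\frac{\sqrt{2\ln2\cdot\E J^2/d}}{\E[J\tanh(\beta J)]}.
\]
\end{proposition}

\begin{proof}
Let $u,v$ be independent uniform variables and put $X=\langle\sigma_u\sigma_v\rangle_\beta$, so that $\E X^2=q_n(\beta,\beta)$. Add a clause on $(u,v)$ with coupling $\eps J$, where $\eps$ is a uniform sign, and let $t=\tanh(\beta J)$. The Gibbs average of the new term is $J(t+\eps X)/(1+\eps tX)$. Its mean over $\eps$ is
\[
Jt\,\frac{1-X^2}{1-t^2X^2}\ge Jt\,(1-X^2).
\]
By~\eqref{eq:mecke}, $\E\langle H\rangle_\beta\ge dn\,\E[Jt]\,(1-q_n(\beta,\beta))$.

Given everything except the signs, each of the $2^n$ values $H(\sigma)$ is centered and subgaussian with variance proxy $\sum_CJ_C^2$. Therefore
\[
\E\max_\sigma H(\sigma)\le\E\Big(2n\ln2\sum_CJ_C^2\Big)^{1/2}\le n\sqrt{2d\ln2\cdot\E J^2}.
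\]
Comparing the two bounds gives the claim.
\end{proof}

\paragraph{NAE-$K$-SAT.}
Let $\chi(y)=-1$ if all $y_s$ are equal, and $\chi(y)=0$ otherwise. Then $-H(\sigma)$ counts the violated clauses of a random NAE-$K$-SAT formula with a Poisson number of clauses. We have
\[
\theta_\beta(\chi)=-\frac{1-e^{-\beta}}{2^{K-1}-1+e^{-\beta}},
\]
so $\tau$ is again positive and strictly increasing.

\begin{coro}\label{cor:NAE}
In random NAE-$K$-SAT, $q_n(\beta_1,\beta_2)\to0$ for every $K\ge2$, every $d>0$ and all distinct $\beta_1,\beta_2\in(0,\infty)$.
\end{coro}

\section{The influence of signs on the free energy}\label{sec:influence}

This section contains two preliminary results. The first says that the free energy fluctuates little as a function of the signs. The second identifies the influence of a sign on a chain with a two-spin correlation. We fix $\beta$ and omit it from $F$, $\theta$, $\tau$ and $\kappa$.

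\subsection{Formalizing the randomness}

We will need instances with a few extra variables. For an integer $0\le p\le\ln n$, let $\Phi_{n,p}$ have $N=n+p$ variables, and let each ordered tuple in $[N]^K$ carry an independent Poisson number of clauses with mean $dn^{1-K}$. Signs and functions are chosen as before. Thus $\Phi_{n,0}=\Phi(n,dn)$, and the clauses of $\Phi_{n,p}$ whose variables all lie in $[n]$ form a copy of $\Phi(n,dn)$.

The \emph{skeleton} of an instance is the instance with its signs erased. Given the skeleton, the sign vector $\eps$ is uniform on $\{-1,1\}^E$. Every function of $\eps$ has a Fourier expansion $f=\sum_{S\subseteq E}\hat f(S)\eps_S$, where $\eps_S=\prod_{e\in S}\eps_e$. We write
\[
\|f\|^2=\sum_S\hat f(S)^2,\qquad \Var f=\sum_{S\ne\emptyset}\hat f(S)^2,
\]
and
\begin{equation}\label{eq:partial}
\partial_ef=\tfrac12\big(f|_{\eps_e=1}-f|_{\eps_e=-1}\big)=\sum_{S\ni e}\hat f(S)\,\eps_{S\setminus\{e\}} .
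\end{equation}
The norm and the variance are taken over the signs only, so they depend on the skeleton. The symbol $\E$ averages over all randomness.

\subsection{Implications of symmetry}

\begin{proposition}\label{prop:var}
In $\Phi_{n,p}$ we have $\E\Var F=O(n/\ln n)$.
\end{proposition}

\begin{proof}
Reversing the signs at a node multiplies $\eps_S$ by $-1$ exactly when $S$ has odd degree at that node. By Observation~\ref{obs:sym}, $\hat F(S)=0$ unless all degrees of $S$ are even. In that case every edge of $S$ lies on a cycle contained in $S$.

Let $g(e)\in\{2,4,\dots,\infty\}$ be the length of the shortest cycle through $e$ in the factor graph. Reversing the sign of $e=(C,s)$ changes each value of $H$ by at most $2\|\chi_C\|_\infty$, so $|\partial_eF|\le\beta\|\chi_C\|_\infty$. Hence
\[
\Var F=\sum_{e}\sum_{S\ni e}\frac{\hat F(S)^2}{|S|}
\le\sum_e\frac{\|\partial_eF\|^2}{g(e)}
\le\beta^2\sum_{e=(C,s)}\frac{\|\chi_C\|_\infty^2}{g(e)} .
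\]

A cycle of length $2j$ uses $j$ variables, $j$ distinct clauses, and two positions in each clause. By~\eqref{eq:mecke}, for large $n$ the expected number of such cycles is at most
\[
N^j\big(K^2N^{K-2}dn^{1-K}\big)^j\le\Lambda^j,\qquad\text{where }\Lambda=2+2K^2d .
\]
Let $r=\lfloor\ln n/(2\ln\Lambda)\rfloor$. The expected number of edges with $g(e)\le2r$ is at most $2r^2\sqrt n$. The functions $\chi_C$ are independent of the graph, and $\E|E|=O(n)$. It follows that $\E\Var F=O(n/r+r^2\sqrt n)$.
\end{proof}

\subsection{Chains and their influence}

Let $U=\{1,\dots,\lfloor n/2\rfloor\}$, and let $W$ be the set of all other variables. Chains will have their endpoints in $U$ and their interiors in $W$. This ensures that attaching a new chain never destroys an old one.

\begin{definition}\label{def:chain}
Let $j\ge1$ and $p_j=(K-1)j-1$. A \emph{$j$-chain} is a sequence of distinct clauses $C_1,\dots,C_j$ with the following properties.
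\begin{enumerate}
\item[(i)] The first variable of $C_1$ and the second variable of $C_j$ are distinct elements of $U$. They are the \emph{endpoints}.
\item[(ii)] For $s<j$, the second variable of $C_s$ is the first variable of $C_{s+1}$.
\item[(iii)] The variables in (ii), together with those in positions $3,\dots,K$ of the clauses, are $p_j$ distinct elements of $W$. They are the \emph{interior variables}, and they occur in no other clause.
\end{enumerate}
The edge $(C_1,1)$ is the \emph{head} of the chain.
\end{definition}

A chain can be recovered from any one of its clauses, by following first and second variables in both directions until $U$ is reached. This has the following consequences.

\begin{observation}\label{obs:chain}
Distinct chains, of any lengths, have no clause in common. Attaching a chain with endpoints in $U$ and new interior variables keeps all existing chains and creates no other chain.
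\end{observation}

\begin{lemma}\label{lem:influence}
Consider a $j$-chain with head $a$ and endpoints $u,v$. Write $\theta_s=\theta(\chi_{C_s})$ and $\Theta=\theta_1\cdots\theta_j$. Let $X$ be the Gibbs average of $\sigma_u\sigma_v$ after the clauses and interior variables of the chain are deleted. Then
\begin{equation}\label{eq:head}
\partial_aF=\zeta\artanh(\Theta X),
\end{equation}
where $\zeta$ is the product of the signs in positions $1$ and $2$ of the clauses of the chain, omitting $\eps_a$. Moreover,
\begin{align}
|\artanh(\Theta X)|&\le\beta\|\chi_{C_1}\|_\infty\prod_{s=2}^j|\theta_s|,\label{eq:size}\\
|\artanh(\Theta X)-\Theta X|&\le\beta\|\chi_{C_1}\|_\infty\prod_{s=2}^j|\theta_s|^3.\label{eq:error}
\end{align}
\end{lemma}

\begin{proof}
The sum of $e^{\beta\chi(y)}$ over $y_3,\dots,y_K$ is an even function of $(y_1,y_2)$. It is therefore a positive multiple of $1+\theta(\chi)y_1y_2$. Apply this to each clause of the chain. Then sum over the other interior variables, using
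\[
\sum_{w=\pm1}(1+xw)(1+x'w)=2(1+xx').
\]
The chain is replaced by the factor $z(1+\eps_a\zeta\Theta\sigma_u\sigma_v)$, where $z>0$ depends only on the skeleton. If $Z^-$ is the partition function after the deletion, then $Z=zZ^-(1+\eps_a\zeta\Theta X)$. This gives~\eqref{eq:head}.

The ratio $(1+\theta_1)/(1-\theta_1)$ is a ratio of two sums, each having $2^{K-1}$ terms $e^{\beta\chi_{C_1}(y)}$. Hence $\artanh|\theta_1|\le\beta\|\chi_{C_1}\|_\infty$. For $x\in[0,1)$ and $t\in[0,1]$, the power series of $\artanh$ gives
\[
\artanh(xt)\le t\artanh x,\qquad 0\le\artanh(xt)-xt\le t^3\artanh x .
\]
Take $x=|\theta_1|$ and $t=|\theta_2\cdots\theta_jX|$ to obtain~\eqref{eq:size} and~\eqref{eq:error}.
\end{proof}

We next count chains and describe the instance as seen from a typical one. Put
\[
c_j=d^{\,j}\,2^{-p_j-2}\,e^{-dKp_j}.
\]
Let $\Phi^{+j}$ be obtained from $\Phi(n,dn)$ by attaching a marked $j$-chain with endpoints $1,2$ and interior variables $n+1,\dots,n+p_j$. Its signs and its functions $\chi_1,\dots,\chi_j$ are drawn independently.

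\begin{lemma}\label{lem:palm}
Suppose that $p,p_j\le\ln n$.
\begin{enumerate}
\item[(a)] For every $\phi\ge0$,
\[
\E\sum_{j\text{-chains of }\Phi_{n,p}}\phi(\chi_{C_1},\dots,\chi_{C_j})=(1+o(1))\,c_jn\,\E\phi(\chi_1,\dots,\chi_j).
\]
\item[(b)] Let $h\ge0$ be a function of an instance with a marked $j$-chain, invariant under relabelings of the variables that preserve $U$. Then
\[
\E\sum_{j\text{-chains }\gamma\text{ of }\Phi_{n,p_j}}h(\Phi_{n,p_j},\gamma)=(1+o(1))\,c_jn\,\E h(\Phi^{+j}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply~\eqref{eq:mecke}. The endpoints and the ordered interior variables can be chosen in
\[
|U|(|U|-1)\cdot|W|(|W|-1)\cdots(|W|-p_j+1)=(1+o(1))(n/2)^{p_j+2}
\]
ways. Each choice has intensity $(dn^{1-K})^j$, and its signs and functions are independent with their usual distributions. The added clauses form a chain exactly when the Poisson process has no clause containing an interior variable. This event has probability
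\[
\exp\big(-dn^{1-K}(N^K-(N-p_j)^K)\big)=(1+o(1))\,e^{-dKp_j}.
\]
Since $p_j+2+(1-K)j=1$, the product of the three factors is $(1+o(1))c_jn$. This proves (a).

Conditioned on the same event, the process is Poisson on the other $N-p_j$ variables, with unchanged intensity. When $p=p_j$, a relabeling that preserves $U$ turns the whole instance into $\Phi^{+j}$. This proves (b).
\end{proof}

\section{The overlap property along an interpolation path}\label{sec:overlap}

Fix a skeleton, disjoint sets of edges $\cA,\cB\subseteq E$, and rates $r_\cA,r_\cB>0$. Give each edge of $\cA$ an exponential label of rate $r_\cA$, and each edge of $\cB$ one of rate $r_\cB$, all independently. List the edges of $\cA\cup\cB$ as $e_1,\dots,e_m$ in increasing order of their labels. Let $\eps'$ be an independent copy of $\eps$, and let $\eps^t$ agree with $\eps'$ on $e_1,\dots,e_t$ and with $\eps$ elsewhere. We call $\eps^0,\dots,\eps^m$ the \emph{interpolation path}. Step $t$ is an \emph{$\cA$-step} if $e_t\in\cA$, and a \emph{$\cB$-step} otherwise.

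For a function $f$ of the signs, averaging over $\eps$ and $\eps'$ gives
\[
Q_t(f):=\E_{\eps,\eps'}\big[f(\eps)f(\eps^t)\big]=\sum_{S:\ e_1,\dots,e_t\notin S}\hat f(S)^2 .
\]
For $f=X_\beta$, this is the contribution of the pair $(1,2)$ to the squared overlap between Gibbs samples from the original instance and from the $t$-th instance.

The term $\hat f(S)^2$ is lost at the first step that touches $S$. The probability that such a step exists and is an $\cA$-step is
\[
w_\cA(S)=\frac{r_\cA|S\cap\cA|}{r_\cA|S\cap\cA|+r_\cB|S\cap\cB|},
\]
with the convention $0/0=0$. Define $w_\cB$ in the same way, and note that $w_\cA+w_\cB\le1$. Finally, let
\[
N_\cA(f)=\sum_S\big(1-w_\cA(S)\big)\hat f(S)^2,\qquad
N_\cB(f)=\sum_S\big(1-w_\cB(S)\big)\hat f(S)^2 .
\]
Thus $N_\cA(f)$ is the expected part of $Q_0(f)$ that is \emph{not lost at $\cA$-steps}. It consists of the part lost at $\cB$-steps and the part $Q_m(f)$ that survives to the end. It is a nonnegative quadratic form bounded by $\|f\|^2$, so
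\begin{equation}\label{eq:triangle}
N_\cA(f)\le2N_\cA(g)+2\|f-g\|^2 .
\end{equation}

The main result of this section compares the two quantities $r_\cA c_j\tau^j$ and $r_\cB c_l\tau^l$, each a product of the rate, the density and the strength of one kind of chain. When the first dominates, almost all of the overlap must be lost at $\cA$-steps.

\begin{theorem}\label{thm:overlap}
Fix $\beta$ with $\tau=\tau(\beta)>0$, and let $\kappa=\kappa(\beta)$. Let $j\ne l$ be positive integers with $p_j,p_l\le\ln n$. Let $\cA$ and $\cB$ be the sets of heads of the $j$-chains and of the $l$-chains of $\Phi(n,dn)$. Then, for all deterministic rates $r_\cA,r_\cB>0$,
\[
\E N_\cA(X_\beta)=O\left(\frac{r_\cB\,c_l\,\tau^l}{r_\cA\,c_j\,\tau^j}+\Big(\frac\kappa\tau\Big)^j+\frac1{c_j\tau^j\ln n}\right).
\]
\end{theorem}

The proof rests on the following inequality, which exchanges the roles of the two kinds of steps.

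\begin{lemma}\label{lem:exchange}
For all disjoint $\cA,\cB\subseteq E$ and every function $f$ of the signs,
\[
\sum_{a\in\cA}N_\cA(\partial_af)\le\frac{2r_\cB}{r_\cA}\sum_{b\in\cB}\|\partial_bf\|^2+\Var f .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:partial}, the left side equals
\[
\sum_S\hat f(S)^2\sum_{a\in S\cap\cA}\big(1-w_\cA(S\setminus\{a\})\big).
\]
Write $A=|S\cap\cA|$ and $B=|S\cap\cB|$. The inner sum is $0$ if $A=0$, and it is $1$ if $A=1$. If $A\ge2$, it equals
\[
\frac{A\,r_\cB B}{r_\cA(A-1)+r_\cB B}\le\frac{2r_\cB}{r_\cA}\,B .
\]
The sets with $A=1$ are nonempty, so together they contribute at most $\Var f$. For the remaining sets, use $\sum_S|S\cap\cB|\hat f(S)^2=\sum_{b\in\cB}\|\partial_bf\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
We apply Lemma~\ref{lem:exchange} to the free energy $F$ of the enlarged instance $\Phi_{n,p_j}$, using the heads of its $j$-chains and $l$-chains. These two sets are disjoint by Observation~\ref{obs:chain}.

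We first bound the expectation of the right side. By~\eqref{eq:head}, \eqref{eq:size} and Lemma~\ref{lem:palm}(a),
\[
\E\sum_{b\in\cB}\|\partial_bF\|^2\le(1+o(1))\,c_ln\,\beta^2\,\E\|\chi\|_\infty^2\,\tau^{l-1}=O(c_l\tau^ln).
\]
By Proposition~\ref{prop:var}, $\E\Var F=O(n/\ln n)$.

By Lemma~\ref{lem:palm}(b), the expectation of the left side is $(1+o(1))c_jn$ times the expectation of $N_\cA(\partial_aF)$ in $\Phi^{+j}$, where $a$ is the head of the marked chain. Deleting that chain leaves $\Phi(n,dn)$, and its endpoints are $1$ and $2$. So~\eqref{eq:head} reads
\[
\partial_aF=\zeta\artanh(\Theta X_\beta),
\]
where $\Theta$ is a product of $j$ independent copies of $\theta(\chi)$ and is independent of $\Phi(n,dn)$.

The function $\artanh(\Theta X_\beta)$ depends only on the signs of $\Phi(n,dn)$. Multiplying it by $\zeta$ adds to each Fourier set a fixed set of edges of the marked chain. By Observation~\ref{obs:chain}, none of these edges is a head, and an edge of $\Phi(n,dn)$ is the head of a chain of a given length in $\Phi^{+j}$ exactly when it is so in $\Phi(n,dn)$. Hence $N_\cA(\partial_aF)$, computed in $\Phi^{+j}$, equals $N_\cA(\artanh(\Theta X_\beta))$, computed in $\Phi(n,dn)$. Combining the two sides and dividing by $c_jn$, we obtain
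\begin{equation}\label{eq:nonlinear}
\E N_\cA\big(\artanh(\Theta X_\beta)\big)=O\left(\frac{r_\cB c_l\tau^l}{r_\cA c_j}+\frac1{c_j\ln n}\right).
\end{equation}

It remains to linearize. The factor $\Theta$ does not depend on the signs, it is independent of $\Phi(n,dn)$, and $\E\Theta^2=\tau^j$. So~\eqref{eq:triangle} and~\eqref{eq:error} give
\[
\tau^j\,\E N_\cA(X_\beta)=\E N_\cA(\Theta X_\beta)
\le2\,\E N_\cA\big(\artanh(\Theta X_\beta)\big)+2\beta^2\,\E\|\chi\|_\infty^2\,\kappa^{j-1}.
\]
Substitute~\eqref{eq:nonlinear} and divide by $\tau^j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose that the Gibbs measures at two temperatures overlap. The next proposition says that, along every interpolation path, either the first system has overlap that it does not lose at $\cA$-steps, or the second has overlap that it does not lose at $\cB$-steps. We choose a path on which Theorem~\ref{thm:overlap} excludes both possibilities. We first deduce the theorem and then prove the proposition.

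\begin{proposition}\label{prop:cross}
Let $\cA,\cB$ be disjoint sets of edges determined by the skeleton of $\Phi(n,dn)$. For all rates $r_\cA,r_\cB>0$ and all $\beta_1,\beta_2$,
\[
\big|\E[X_{\beta_1}X_{\beta_2}]\big|\le\sqrt{\E N_\cA(X_{\beta_1})}+\sqrt{\E N_\cB(X_{\beta_2})} .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\tau_i=\tau(\beta_i)$ and $\kappa_i=\kappa(\beta_i)$. By symmetry we may assume that $\tau_1>\tau_2>0$. Let
\[
\delta=\max\big\{\sqrt{\tau_2/\tau_1},\ \kappa_1/\tau_1,\ \kappa_2/\tau_2\big\}<1 .
\]
The formula for $c_j$ shows that there is a constant $L\ge1$ with $c_j\tau_i^j\ge e^{-Lj}$ for all $j\ge1$ and $i=1,2$. Set
\[
k=\Big\lfloor\frac{\ln\ln n}{4L}\Big\rfloor .
\]
For large $n$ we have $k\ge1$ and $p_k\le p_{2k}\le\ln n$. Let $\cA$ be the set of heads of the $2k$-chains and $\cB$ the set of heads of the $k$-chains. Choose the rates
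\[
r_\cA=\frac1{c_{2k}(\tau_1\tau_2)^{k}},\qquad r_\cB=\frac1{c_k(\tau_1\tau_2)^{k/2}} .
\]
Then
\[
\frac{r_\cB\,c_k\,\tau_1^{k}}{r_\cA\,c_{2k}\,\tau_1^{2k}}
=\frac{r_\cA\,c_{2k}\,\tau_2^{2k}}{r_\cB\,c_k\,\tau_2^{k}}
=\Big(\frac{\tau_2}{\tau_1}\Big)^{k/2}\le\delta^k .
\]

Apply Theorem~\ref{thm:overlap} at $\beta_1$ with $(j,l)=(2k,k)$. Apply it again at $\beta_2$ with $(j,l)=(k,2k)$ and the roles of $\cA$ and $\cB$ interchanged. Both applications concern the same interpolation path, and they give
\[
\E N_\cA(X_{\beta_1})+\E N_\cB(X_{\beta_2})=O\Big(\delta^k+\frac{e^{2Lk}}{\ln n}\Big)=O\big((\ln n)^{-c'}\big),
\]
where $c'=\min\{1/2,\ \ln(1/\delta)/(4L)\}>0$. By Proposition~\ref{prop:cross} and~\eqref{eq:qX}, we conclude that $q_n(\beta_1,\beta_2)=O((\ln n)^{-c'/2})$. The theorem follows with $c=c'/3$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cross}}

\begin{proof}
Fix the skeleton, and let $f=X_{\beta_1}$ and $g=X_{\beta_2}$. Then $\|f\|,\|g\|\le1$. We split the correlation of $f$ and $g$ into the part lost at $\cA$-steps and the rest:
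\[
\E_\eps[fg]=\sum_Sw_\cA(S)\hat f(S)\hat g(S)+\sum_S\big(1-w_\cA(S)\big)\hat f(S)\hat g(S).
\]
We have $w_\cA^2\le w_\cA\le1-w_\cB$. By the Cauchy--Schwarz inequality, the first sum is at most $\|f\|\sqrt{N_\cB(g)}$ in absolute value. Similarly, $(1-w_\cA)^2\le1-w_\cA$, so the second sum is at most $\sqrt{N_\cA(f)}\,\|g\|$ in absolute value. Averaging over the skeleton and applying Jensen's inequality completes the proof.
\end{proof}

\end{document}
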